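# Counting algebraic numbers of bounded Mahler measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that at most $\exp(CT^2\sqrt{d\log T})$ algebraic numbers of degree at most $d$ have Mahler measure in $(1,T]$. For fixed $T$ the previous bound was exponential in $d$. It follows that the number of integer polynomials of degree at most $d$ and bounded measure is $\exp(\Theta(\sqrt d))$. For nonreciprocal numbers we obtain a bound polynomial in $d$. We also show that exponential growth begins exactly at $T\asymp\sqrt d$, both for all polynomials and for Salem numbers.

## 1. Introduction

The Mahler measure of $f=c\prod(z-\alpha)$ is $M(f)=|c|\prod\max(1,|\alpha|)$. The measure $M(\alpha)$ of an algebraic number is that of its minimal polynomial over $\mathbb Z$. A Salem number equals its own measure. Put
$$N(d,T)=\#\{0\ne f\in\mathbb Z[z]:\ \deg f\le d,\ M(f)\le T\},$$
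and let $\mathrm{Sal}_m(Q)$ be the number of Salem numbers of degree $2m+2$ in $(1,Q]$.

### Previous results

In fixed degree these counts are well understood. Chern and Vaaler [CV] found the asymptotics of $N(d,T)$ as $T\to\infty$. Götze and Gusakova [GG] proved
$$\mathrm{Sal}_m(Q)=\omega_mQ^{m+1}+O_m(Q^m),\qquad \omega_m=\frac{2^{m(m+1)}}{m+1}\prod_{k=0}^{m-1}\frac{k!^2}{(2k+1)!}.$$

The problems of Lehmer and Salem concern the opposite regime, where the measure is bounded and the degree grows. For $T=1$, Boyd and Montgomery [BM] counted products of cyclotomic polynomials. Their result gives
$$\log N(d,1)\sim\kappa\sqrt d,\qquad \kappa=\pi^{-1}\sqrt{105\,\zeta(3)}.\tag{1}$$
For fixed $T>1$, the best bounds known to me are exponential in $d$. They are due to Dubickas and Konyagin [DK] (see [Sm, §11]), who proved
$$\tfrac12T^{d+1}(d+1)^{-(d+1)/2}<N(d,T)<T^{\,d(1+16\log\log d/\log d)}$$
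for $T\ge1.3247\ldots$ and large $d$. In the special case where the measure is exactly an integer $k$, Dubickas [Du] obtained the upper bound $\exp\big(11(kd)^{2/3}(\log kd)^{4/3}\big)$ for large $d$.

### New results

All constants, including implied ones, are absolute unless indicated.

**Theorem 1.** *There is a constant $C$ such that the following hold for all $d\ge1$ and $T\ge1$.*

*(a) At most $\exp(CT^2\sqrt{d\log T})$ algebraic numbers $\alpha$ of degree at most $d$ satisfy $1<M(\alpha)\le T$.*

*(b) $N(d,1)\le N(d,T)\le N(d,1)\exp(CT^2\sqrt{d\log T})$.*

Together with (1), this determines the order of growth:
$$\log N(d,T)\asymp_T\sqrt d\qquad\text{for every fixed }T\ge1.$$
Moreover, the upper and lower limits of $d^{-1/2}\log N(d,T)$ both tend to $\kappa$ as $T\to1$. Lehmer's conjecture is the stronger assertion that $N(d,T)=N(d,1)$ for some $T>1$ and all $d$.

Part (a) shows that a bounded interval contains at most $e^{O(\sqrt d)}$ Salem numbers of degree at most $d$, the constant depending on the interval. It also shows that at most $e^{O_\varepsilon(\sqrt d)}$ algebraic parameters in $[\frac12+\varepsilon,1)$ of degree at most $d$ give a Bernoulli convolution of dimension less than $1$. Indeed, such parameters have measure bounded in terms of $\varepsilon$, by results of Hochman, Breuillard and Varjú [V, §1].

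Write $f^*(z)=z^{\deg f}f(1/z)$.

**Theorem 2.** *At most $T(4d+3)^{16T^4}$ polynomials $f\in\mathbb Z[z]$ satisfy $\deg f\le d$, $f(0)>0$, $M(f)\le T$ and have no root in common with $f^*$.*

So nonreciprocal algebraic numbers of bounded measure are only polynomially many in the degree. The same holds for Pisot numbers in a bounded interval, and for expanding polynomials (all roots outside the closed unit disc) with a given constant term. The exponent must grow with $T$: for each $k\ge3$ and large $d$ there are $\gg_k d^{k-1}$ expanding polynomials of measure $k$ [Du].

Protasov and Zaitseva [PZ] asked for the growth of the number of self-affine 2-attractors in $\mathbb R^d$. They showed that it is at least quadratic, and at most the number of monic expanding polynomials of degree $d$ with constant term $\pm2$. By Theorem 2 the growth is polynomial.

**Theorem 3.**

*(a) For all $d\ge1$ and $T\ge1$, we have $N(d,T)=e^{O(d)}(1+T/\sqrt d)^{d+1}$.*

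*(b) There is a constant $C$ such that $\mathrm{Sal}_m(Q)=e^{O(m)}\omega_mQ^{m+1}$ for all $m\ge3$ and $Q\ge C\sqrt m$.*

*(c) Let $T=T(d)\ge1$ and $Q=Q(m)\ge1$. Then $\log N(d,T)=o(d)$ if and only if $T=o(\sqrt d)$. Likewise, $\log(1+\mathrm{Sal}_m(Q))=o(m)$ if and only if $Q=o(\sqrt m)$.*

The exponent $\sqrt d$ is sharp in Theorem 1(b). I do not know whether it is sharp in Theorem 1(a).

### Method

We reveal the Taylor coefficients of $f^*/f$ or $zf'/f$ one at a time, and show that each can usually be predicted from the earlier ones. Counting by prediction goes back to Pisot's sequences and the Erdős–Kahane argument. Our predictor (Lemma 4) uses nested orthogonal projections, as in mistake bounds for online learning, and does not need to know the roots.

The use of Blaschke products for $f^*/f$ is due to Salem and Smyth (see [Sm]). Bounding power sums by discriminants is classical; see [RY] for a recent application to Salem numbers. These tools give Theorem 1 up to a factor $\sqrt{\log d}$ in the exponent. We remove that factor by using resultants between different members of the family.

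## 2. A counting lemma

For a real power series $F=\sum F_kz^k$, put $\|F\|_n=(\sum_{k\le n}F_k^2)^{1/2}$. If $b$ is analytic and $|b|\le1$ in the unit disc, Parseval's identity gives
$$\|bF\|_n\le\|F\|_n,\qquad \|zb'\|_n\le n.\tag{2}$$

Let $\Lambda(n,X)=\log\#\{t\in\mathbb Z^n:\sum t_i^2\le X\}$. We need three estimates:
$$\Lambda(n,X)\le X\log(2n+1),\tag{3}$$
$$\Lambda(n,X)\ll\min\big(n^{3/4}X^{1/4},\ n^{1/4}X^{3/4}\big),\tag{4}$$
$$\Lambda(n,X)=n\log\big(1+\sqrt{X/n}\big)+O(n).\tag{5}$$
For (3), each $t$ is a sum of $\lfloor X\rfloor$ vectors from $\{0,\pm e_1,\dots,\pm e_n\}$. For the others, put $\vartheta(s)=\sum_{j\in\mathbb Z}e^{-sj^2}$, so that $\Lambda\le sX+n\log\vartheta(s)$ for all $s>0$. Since $\log\vartheta(s)\ll\min(s^{-1/3},s^{-3})$, the choices $s=(n/X)^{3/4}$ and $s=(n/X)^{1/4}$ give (4). Since $\vartheta(s)\le1+\sqrt{\pi/s}$, the choice $s=n/X$ gives the upper bound in (5). An inscribed cube gives the lower bound.

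**Lemma 4.** *Let $0\le\ell\le n$ and $\beta,\gamma,\delta>0$. Let $\mathcal S$ be a finite set of real polynomials of degree at most $n$, all congruent modulo $z^\ell$. Suppose that:*

1. *the lowest nonzero coefficient of the difference of two distinct members has absolute value at least $\delta$;*
2. *for each $S\in\mathcal S$ there is a real series $B$ with $B(0)=1$, $\|B\|_n\le\beta$ and $\|BS\|_n\le\gamma$.*

*Then $\log\#\mathcal S\le\Lambda(n+1-\ell,\ 16\beta^2\gamma^2/\delta^2)$.*

*Proof.* After multiplying $\mathcal S$ and $\delta$ by $\beta/\gamma$, we may assume $\gamma=\beta$. Form the rooted tree whose nodes at level $k$, for $\ell\le k\le n+1$, are the residues of $\mathcal S$ modulo $z^k$.

Consider the Euclidean space of pairs $(B,G)$ of real polynomials of degree at most $n$. To a node $\sigma$ at level $k$ attach the affine subspace
$$A_\sigma=\{(B,G):\ B(0)=1,\ G\equiv B\sigma \bmod z^k\}.$$
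Let $\xi_\sigma$ be its point of least norm. By hypothesis 2, $\|\xi_\sigma\|^2\le2\beta^2$. If $\tau$ is a child of $\sigma$, then $A_\tau\subset A_\sigma$, so
$$\|\xi_\tau-\xi_\sigma\|^2=\|\xi_\tau\|^2-\|\xi_\sigma\|^2.\tag{6}$$

Let $\tau_1,\tau_2$ be children of $\sigma$, with coefficients $s_1,s_2$ at $z^k$. Write $\xi_{\tau_i}=(B_i,G_i)$. Modulo $z^{k+1}$,
$$(s_1-s_2)z^k\equiv B_1B_2(\tau_1-\tau_2)\equiv G_1(B_2-B_1)-B_1(G_2-G_1).$$
By Cauchy–Schwarz,
$$|s_1-s_2|\le\sqrt2\,\beta\,\|\xi_{\tau_1}-\xi_{\tau_2}\|.\tag{7}$$

Order the children of $\sigma$ by their coefficient at $z^k$. Label them in this order by consecutive integers, giving the label $0$ to a child $\tau_0$ that minimizes $\|\xi_{\tau_0}-\xi_\sigma\|$. By hypothesis 1 and (7), the child $\tau$ with label $t$ satisfies
$$\delta|t|\le\sqrt2\,\beta\|\xi_\tau-\xi_{\tau_0}\|\le2\sqrt2\,\beta\|\xi_\tau-\xi_\sigma\|.$$
A member of $\mathcal S$ is determined by the labels $t_\ell,\dots,t_n$ along its path. Squaring and telescoping with (6) gives $\delta^2\sum t_k^2\le16\beta^4$. ∎

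## 3. Proof of Theorem 2

Put $\tilde\alpha=\alpha$ if $|\alpha|\le1$, and $\tilde\alpha=1/\bar\alpha$ otherwise. For a nonzero real polynomial $f$ define
$$\Omega_f(z)=\prod_{f(\alpha)=0}\big(1-\overline{\tilde\alpha}\,z\big),$$
with roots counted with multiplicity. This real polynomial has no zeros in the open unit disc, and $\Omega_f(0)=1$. On the unit circle,
$$|f|=|f^*|=M(f)\,|\Omega_f|.\tag{8}$$

Fix $a=f(0)$, which is an integer in $[1,T]$. Let $f\ne g$ be as in Theorem 2, both with constant term $a$. The fractions $f^*/f$ and $g^*/g$ are reduced, so they are distinct. Their difference is $(f^*g-g^*f)/(fg)$. Its lowest nonzero term therefore has degree at most $2d$ and a coefficient of absolute value at least $a^{-2}$.

Take $B=f/(a\Omega_f)$, so that $B(0)=1$. By (8), both $B$ and $B\cdot f^*/f$ are analytic and bounded by $T/a$ in the disc. Apply Lemma 4 to the truncations of the series $f^*/f$, with $n=2d$, $\ell=0$, $\beta=\gamma=T/a$ and $\delta=a^{-2}$. By (3) there are at most $(4d+3)^{16T^4}$ polynomials for each $a$. ∎

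## 4. A first bound for all irreducible polynomials

In §§4–5 fix $d\ge2$, $T=e^\lambda$ and an integer $a\in[1,T]$. Let $\mathcal F$ be the set of nonconstant irreducible $f\in\mathbb Z[z]$ with $\deg f\le d$, $M(f)\le T$ and $f(0)=a$. Distinct members have no common root. Put
$$E_1=d\log(dT),\qquad K_1=T^2\sqrt{E_1},$$
$$S_f=\frac{zf'}{f},\qquad w_f=\frac{z\Omega_f'}{\Omega_f}=-\sum_{k\ge1}p_k(f)z^k,\qquad p_k(f)=\sum_{f(\alpha)=0}\tilde\alpha^k\in\mathbb R.$$
We write $\mathbb E_{\mathcal G}$ for the average over $f\in\mathcal G$.

**Lemma 5.** *For $1\le n\le d$ and nonempty $\mathcal G\subset\mathcal F$,*
$$\|\mathbb E_{\mathcal G}\,w_f\|_n^2\le2n\Big(2d\lambda+\frac12+\frac{d\log(2d^2)}{\#\mathcal G}\Big).$$
*In particular, $\|w_f\|_n^2\ll nE_1$ for every $f\in\mathcal F$.*

*Proof.* The identity $|1-\alpha\bar\beta|^2-|\alpha-\beta|^2=(1-|\alpha|^2)(1-|\beta|^2)$ shows that
$$|\alpha-\beta|\le\max(1,|\alpha|)\max(1,|\beta|)\,\big|1-\tilde\alpha\overline{\tilde\beta}\big|$$
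when $\alpha,\beta$ lie on the same side of the unit circle. When they lie on opposite sides, equality holds. For $|x|\le1$ and $0<r<1$ we also have
$$|1-x|\le r^{-1/2}|1-rx|,\tag{9}$$
because $|1-rx|^2-r|1-x|^2=(1-r)(1-r|x|^2)$.

Take $r=e^{-1/d^2}$ and set
$$I(f,g)=\sum_{k\ge1}\frac{r^k}{k}p_k(f)p_k(g)=-\sum_{f(\alpha)=0}\ \sum_{g(\beta)=0}\log\big|1-r\tilde\alpha\overline{\tilde\beta}\big|.$$
If $f\ne g$, the resultant is a nonzero integer, so
$$0\le\log|\operatorname{Res}(f,g)|\le2d\lambda+\tfrac12-I(f,g).$$
If $f=g$, the discriminant gives the same upper bound $2d\lambda+\frac12$ for the sum of the terms with $\alpha\ne\beta$. Each term with $\alpha=\beta$ is at most $-\log(1-r)\le\log(2d^2)$.

Averaging over $(f,g)\in\mathcal G^2$, we find that $\sum_kr^kk^{-1}(\mathbb E_{\mathcal G}p_k)^2$ is at most the bracket in the statement. Finally, $r^k/k\ge1/(2n)$ for $k\le n$. ∎

For $0<|\alpha|<1$ put
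$$h(\alpha)=\log\frac1{|\alpha|},\qquad b_\alpha=\frac{\alpha-z}{1-\bar\alpha z},\qquad v_\alpha=\frac{zb_\alpha'}{b_\alpha}=\sum_{k\ge1}(\bar\alpha^k-\alpha^{-k})z^k.$$
With sums taken over the roots of $f$ in the open unit disc,
$$S_f=w_f+\sum v_\alpha,\qquad \sum h(\alpha)=\log\frac{M(f)}a\le\lambda.\tag{10}$$
If $b$ is the product of the $b_\alpha$ over a conjugation-invariant set of these roots, then $b$ has real coefficients, $|b|\le1$ in the disc, and $|b(0)|\ge a/T$.

The *$n$-prefix* of $f$ is its residue modulo $z^{n+1}$. If $f,g\in\mathcal F$ first differ at $z^k$, then
$$S_f-S_g=\frac{k(f_k-g_k)}a\,z^k+\cdots.\tag{11}$$
Hence the $n$-prefix of $f$ and the residue of $S_f$ modulo $z^{n+1}$ determine each other.

For a real polynomial $Z$, call an $n$-prefix *$(Z,\Gamma)$-controlled* if some real series $B$ satisfies
$$B(0)=1,\qquad\|B\|_n\le T/a,\qquad\|B(S_f-Z)\|_n\le (T/a)\,\Gamma,$$
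where $f$ has that prefix. Suppose $n/2<\ell\le n$, and fix $Z$, $\Gamma$ and an $(\ell-1)$-prefix. By (11), Lemma 4 applies with $\delta=n/(2a)$ and gives
$$\log\#\{(Z,\Gamma)\text{-controlled $n$-prefixes extending it}\}\le\Lambda\big(n+1-\ell,\ 64T^4\Gamma^2/n^2\big).\tag{12}$$

Let $b$ be the product over all roots of $f$ in the open disc, and take $B=b/b(0)$. By (10), $bS_f=zb'+bw_f$. So (2) shows that
$$\text{the $n$-prefix of $f$ is }(0,\ n+\|w_f\|_n)\text{-controlled.}\tag{13}$$

**Proposition 6.** *We have $\#\mathcal F\le e^{O(K_1)}$. Moreover, for $1\le n\le d$:*

*(i) each $n$-prefix belongs to at most $\exp\big(O(K_1^{3/2}n^{-1/2})\big)$ members of $\mathcal F$;*

*(ii) each $(n-1)$-prefix extends to at most $\exp\big(O(K_1^{1/2})\big)$ $n$-prefixes.*

*Proof.* By (13) and Lemma 5, every $n$-prefix is $(0,\Gamma)$-controlled with $\Gamma^2\ll nE_1$. The second argument of $\Lambda$ in (12) is then $O(K_1^2/n)$. Taking $\ell=n$ and using (4) gives (ii).

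Now take $\ell=\lfloor n/2\rfloor+1$. By (4), the logarithm of the number of $n$-prefixes extending a given $\lfloor n/2\rfloor$-prefix is
$$\ll\min\big((nK_1)^{1/2},\ K_1^{3/2}n^{-1/2}\big).$$
Sum this over the lengths $d,\lfloor d/2\rfloor,\lfloor d/4\rfloor,\dots,1$. The terms decay geometrically on both sides of $K_1$, so the total is $O(K_1)$. Summing only over lengths greater than a given $n$ proves (i). ∎

## 5. Proof of Theorem 1

We use the following consequence of Dobrowolski's theorem [Do]. There is $c_0>0$ such that every algebraic $\alpha$ of degree at most $d$ with $M(\alpha)>1$ satisfies
$$\log M(\alpha)\ge\lambda_0:=c_0(\log2d)^{-3}.$$
Both parts of Theorem 1 are trivial if $\lambda<\lambda_0$, so assume $\lambda\ge\lambda_0$. Our main task is to prove
$$\log\#\mathcal F\ll T^2\sqrt{d\lambda}.\tag{14}$$

If $d$ is bounded or $T>d^{1/100}$, then $\log(dT)\ll\lambda$, and Proposition 6 gives (14). So assume that $d$ is large and $T\le d^{1/100}$. Put
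$$E=d\lambda,\qquad K=\lceil T^2\sqrt E\,\rceil,\qquad n_1=\lceil K\log^6d\rceil,\qquad N_0=d^4\,5^K.$$
Then
$$d^{0.45}\le K\le n_1\le d^{0.53}\le E,\qquad E_1\ll d\log d,\qquad K_1\ll K\log^2d.\tag{15}$$
In Lemmas 7–9, $1\le n\le n_1$, and $w_f$ is identified with its truncation to degree $n$.

### Averages over large subfamilies

**Lemma 7.** *Let $\mathcal G\subset\mathcal F$ with $\#\mathcal G\ge N_0$. Let $\pi_V$ be the orthogonal projection onto a subspace $V$ of the real polynomials of degree at most $n$. Then*
$$\mathbb E_{\mathcal G}\|\pi_Vw_f\|_n^2\ll nE\,(1+\dim V/K).$$

*Proof.* Splitting $V$ orthogonally, we may assume $\dim V\le K$. By Lemma 5, the average of $w_f$ over any $d^2$ members of $\mathcal F$ has norm at most $C_1\sqrt{nE}$, for a constant $C_1$. So for each unit vector $y$, fewer than $d^2$ members satisfy $\langle w_f,y\rangle>C_1\sqrt{nE}$.

Let $y$ range over a $\frac12$-net of the unit sphere of $V$ with at most $5^K$ points. It follows that $\|\pi_Vw_f\|_n\le2C_1\sqrt{nE}$ with at most $d^25^K$ exceptions. The exceptions contribute $O(nE_1/d^2)=O(nE)$ to the average. ∎

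**Lemma 8.** *Let $\mathcal G\subset\mathcal F$ with $\#\mathcal G\ge N_0$. For each $f\in\mathcal G$, let $c_f\in[-1,1]$, and let $b_f$ be a product of at most $\mu$ factors $b_\alpha$ that has real coefficients. Then for every integer $D\ge K$,*
$$\|\mathbb E_{\mathcal G}\,c_fb_fw_f\|_n^2\ll nE\,\frac DK+nE_1\frac\mu D.$$

*Proof.* Fix a real polynomial $y$ of degree at most $n$ and norm $1$. Integrals are over the unit circle with normalized measure. Divide the circle into arcs $I_1,\dots,I_D$ with $\int_{I_j}|y|^2=1/D$.

Let $V$ be spanned by the vectors representing the real and imaginary parts of the functionals $w\mapsto\int_{I_j}w\bar y$. Then $\dim V\le2D$, and $V$ does not depend on $f$.

Let $s_f$ be a step function which on each $I_j$ equals one of the values of $b_f$ there. Then $|s_f|=1$, and
$$\Big|\int s_fw_f\bar y\Big|=\Big|\int s_f(\pi_Vw_f)\bar y\Big|\le\|\pi_Vw_f\|_n.$$
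The total variation of $b_f$ on the circle is at most $2\pi\mu$. On $I_j$ we have $|b_f-s_f|^2\le2\operatorname{Var}_{I_j}b_f$. Hence $\int|b_f-s_f|^2|y|^2\le4\pi\mu/D$, and
$$\Big|\int b_fw_f\bar y\Big|\le\|\pi_Vw_f\|_n+\sqrt{4\pi\mu/D}\ \|w_f\|_n.$$
Average over $f$, apply Lemmas 7 and 5, and take the supremum over $y$. ∎

### Roots close to the circle

At scale $n$, call a root $\alpha$ in the open disc *shallow* if $h(\alpha)\le(\log d)/(20n)$, and *deep* otherwise. By (10), $f$ has at most
$$\mu=20n\lambda/\log d$$
deep roots. Let $Z_f$ be the sum of $v_\alpha$ over the shallow roots of $f$.

**Lemma 9.** *There is a set $\mathcal Z_n$ of real polynomials with $\log\#\mathcal Z_n\ll d^{1/5}\log d$ such that every $f\in\mathcal F$ satisfies $\|Z_f-Z\|_n\ll\sqrt{nE}$ for some $Z\in\mathcal Z_n$.*

*Proof.* We use Maurey's sampling argument. For a shallow root $\alpha=e^{-h+i\theta}$, the coefficientwise real part of $v_\alpha/h$ is
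$$u_{h,\theta}=-2\sum_{k\ge1}\frac{\sinh kh}h\cos(k\theta)\,z^k.$$
Since $\sinh x\le xe^x$, we have $\|u_{h,\theta}\|_n\le2n^{3/2}d^{1/20}$.

Choose each shallow root with probability $h(\alpha)/\lambda$ and let $u$ be the corresponding series. With the remaining probability let $u=0$. This is possible by (10). Since $Z_f$ is real, $\lambda u$ has mean $Z_f$.

The average of $J=\lceil d^{1/5}\rceil$ independent copies of $\lambda u$ differs from $Z_f$ by mean square norm at most
$$4\lambda^2n^3d^{-1/10}=nE\cdot4\lambda n^2d^{-11/10}\ll nE,$$
by (15). Fix an outcome that achieves this bound.

For $k\le n$ and $h$ in the shallow range, the coefficients of $u_{h,\theta}$ have partial derivatives of size $d^{O(1)}$. So rounding each sampled $(h,\theta)$ to a fixed grid of $d^{O(1)}$ points changes the average by at most $1$ in norm. There are $d^{O(J)}$ possible rounded averages. ∎

### Popular prefixes

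Call a prefix *popular* if at least $N_1=e^KN_0$ members of $\mathcal F$ have it. Note that $\log N_1\ll K$, and that $\#\mathcal Z_n\le e^K$ because $d$ is large.

**Lemma 10.** *For $0\le n\le n_1$ there are at most $e^{O(K)}$ popular $n$-prefixes.*

*Proof.* There is at most one $0$-prefix. For $n\ge1$, we bound the number $P$ of popular $n$-prefixes extending a given $\lfloor n/2\rfloor$-prefix.

*Case $n\le K$.* Apply Lemma 7, with $V$ the whole space, to the members having a given popular prefix. One of them has $\|w_f\|_n^2\ll nE$. By (13) and $n\le E$, the prefix is $(0,\Gamma)$-controlled with $\Gamma^2\ll nE$. Then (12) and (4) give
$$\log P\ll(nK)^{1/2}.\tag{16}$$

*Case $n>K$.* Given a popular prefix, Lemma 9 and the pigeonhole principle provide $Z\in\mathcal Z_n$ and a set $\mathcal G$ of at least $N_0$ members with that prefix, all satisfying $\|Z_f-Z\|_n\ll\sqrt{nE}$.

Let $S$ be the common residue of the $S_f$ modulo $z^{n+1}$. Let $b_f$ be the product of the $b_\alpha$ over the deep roots of $f$. Put
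$$c_f=\frac{a}{T\,b_f(0)}\in[-1,1],\qquad B=\frac Ta\,\mathbb E_{\mathcal G}\,c_fb_f.$$
Then $B(0)=1$ and $\|B\|_n\le T/a$. By (10),
$$B(S-Z)\equiv\frac Ta\,\mathbb E_{\mathcal G}\,c_f\big(zb_f'+b_f(Z_f-Z)+b_fw_f\big)\pmod{z^{n+1}}.$$
By (2), the first two terms in the bracket have norm $O(\sqrt{nE})$. For the third, use Lemma 8 with $D=\lceil\sqrt{nK}\,\rceil$, noting that $E_1\mu\ll nE$. The prefix is therefore $(Z,\Gamma)$-controlled with
$$\Gamma^2\ll nE\Big(\frac DK+\frac nD\Big)\ll nE\sqrt{n/K}.$$
The second argument of $\Lambda$ in (12) is now $O(K^{3/2}n^{-1/2})$. Using (4), summing over $Z$, and then using (15), we get
$$\log P\ll K(K/n)^{1/8}+d^{1/5}\log d\ll K(K/n)^{1/8}.\tag{17}$$

Truncations of popular prefixes are popular. The sum of (16) and (17) over the lengths $n,\lfloor n/2\rfloor,\dots,1$ is $O(K)$. ∎

### Completion of the proof

By Proposition 6(i) and (15), each $n_1$-prefix belongs to at most $e^{O(K)}$ members of $\mathcal F$. By Lemma 10, at most $e^{O(K)}$ members have a popular $n_1$-prefix.

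Every other member has a shortest unpopular prefix, say its $n$-prefix with $n\le n_1$. If $n=0$, then $\#\mathcal F<N_1$ and we are done. Otherwise there are:

- at most $n_1$ choices of $n$;
- at most $e^{O(K)}$ choices of the popular $(n-1)$-prefix, by Lemma 10;
- at most $e^{O(K)}$ choices of its extension, by Proposition 6(ii);
- fewer than $N_1$ members with the resulting $n$-prefix.

Thus $\#\mathcal F\le e^{O(K)}$, which is (14).

*Part (a).* We may assume $d\ge2$. Each $\alpha$ being counted is a root of a member of $\mathcal F$ for some $a\le T$. This costs a further factor of at most $dT$. Since $\lambda\ge\lambda_0$, we have $\log(dT)\ll T^2\sqrt{d\lambda}$.

*Part (b).* Write $f=c\,\Phi\,g_1\cdots g_s$. Here $c\le T$ is a positive integer, $M(\Phi)=1$, and the $g_i$ are minimal polynomials of measure greater than $1$. Then $s\le u:=\lambda/\lambda_0$.

Let $d_i=\deg g_i$. Let $\lambda_i$ be the least number of the form $2^{-j}\lambda$, $j\ge0$, that is at least $\log M(g_i)$. Then $\sum d_i\le d$ and $\sum\lambda_i\le2\lambda$. There are at most $T(3du)^u$ choices of $c$ and the list of pairs $(d_i,\lambda_i)$. The logarithm of this number is
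$$\ll\lambda(1+\lambda)(\log2d)^4\ll T^2\sqrt{d\lambda}.$$
For a given list, part (a) and Cauchy–Schwarz bound the number of tuples $(g_i)$ by
$$\exp\Big(CT^2\sum_i\sqrt{d_i\lambda_i}\Big)\le\exp\big(CT^2\sqrt{2d\lambda}\big).$$
Finally, there are at most $N(d,1)$ choices of $\Phi$. ∎

## 6. Proof of Theorem 3

### Upper bounds

We use a theorem of Birman and Solomjak [BS]. For every $\varepsilon>0$, the set of functions on $[0,2\pi]$ with $\int(|u|+|u'|+|u''|)\le1$ can be covered by $\exp(O(\varepsilon^{-1/2}))$ sets of diameter at most $\varepsilon$ in the uniform norm.

**Proposition 11.** *For every $L\ge1$,*
$$N(d,T)\le\exp\Big(O(d/\sqrt L)+\Lambda(d+1,\,4e^{2L+1}T^2)\Big),$$
$$\mathrm{Sal}_m(Q)\le\exp\Big(O(m/\sqrt L)+\Lambda(m+1,\,4e^{2L+1}Q^2)\Big).$$

*Proof.* Let $r=e^{-1/d}$. For $f$ counted by $N(d,T)$, put $u_f(\theta)=\log|\Omega_f(re^{i\theta})|$. By (8) and (9),
$$|f(e^{i\theta})|\le e^{1/2}\,T\,e^{u_f(\theta)}.$$
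For $|x|\le r$, the second derivative of $\log|1-xe^{i\theta}|$ is at most $|1-xe^{i\theta}|^{-2}$ in absolute value. This has mean $(1-|x|^2)^{-1}\ll d$, so $\int|u_f''|\ll d^2$. Since $u_f$ is periodic with mean zero, the same bound holds for $u_f'$ and $u_f$.

The polynomials therefore fall into $\exp(O(d/\sqrt L))$ classes, within each of which $|u_f-u_g|\le L$. Fix a class and a member $g$ of it, and put $W(z)=1/\Omega_g(rz)$. Every $f$ in the class has $|fW|\le e^{L+1/2}T$ on the circle.

Let $t_k=\lfloor(fW)_k+\frac12\rfloor$. Then $|t_k|\le2|(fW)_k|$, so $\sum t_k^2\le4e^{2L+1}T^2$. Since $W(0)=1$, the coefficient $(fW)_k$ is the integer $f_k$ plus a fixed linear function of $f_0,\dots,f_{k-1}$. Hence $t_0,\dots,t_d$ determine $f$. This proves the first bound.

For the second, take $d=2m+2$ and $T=Q$. The minimal polynomial of a Salem number is monic and reciprocal, so $t_1,\dots,t_{m+1}$ already determine it. ∎

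### Constructing Salem numbers

**Proposition 12.** *There are $c,C>0$ such that $\mathrm{Sal}_m(Q)\ge cQ\,(cQ/\sqrt n)^n$ whenever $m\ge3$, $Q\ge Cm^{2/5}$ and $1\le n\le m$.*

*Proof.* Consider symmetric Laurent polynomials $R=r_0+\sum_{1\le j<m}r_j(z^j+z^{-j})$, and let $\|R\|_\infty$ be the maximum of $|R|$ on the unit circle.

*Step 1: the roots.* Let $q\in[Q/8,Q/4]$ be an integer. Let $R$ have integer coefficients and $\|R\|_\infty\le Q/16$. Put
$$F_{q,R}(z)=(z^m+z^{-m})(z+z^{-1}-q)+R(z).$$
At the points $e^{\pi ij/m}$, $0\le j\le m$, the first term alternates in sign and dominates $R$. This gives $2m$ roots on the unit circle.

Also $F_{q,R}(1)<0$. The maximum principle gives $|R(Q)|\le Q^{m-1}\|R\|_\infty$, so $F_{q,R}(Q)>0$. The remaining two roots are therefore $\tau^{\pm1}$ with $1<\tau<Q$.

If no root is a root of unity, Kronecker's theorem shows that the monic polynomial $z^{m+1}F_{q,R}$ is irreducible. Then $\tau$ is a Salem number of degree $2m+2$. Distinct pairs $(q,R)$ give distinct polynomials.

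*Step 2: many choices of $R$.* Let $\Psi(\theta)=\sum_{|j|<n}(1-|j|/n)e^{ij\theta}\ge0$ be the Fejér kernel, and put $\theta_k=\pi(k+\frac12)/n$. For $y\in[-1,1]^n$ define
$$R_y(e^{i\theta})=\frac1{2n}\sum_{k=0}^{n-1}y_k\big(\Psi(\theta-\theta_k)+\Psi(\theta+\theta_k)\big).$$
Its coefficients are $r_j=\frac1n(1-\frac jn)\sum_ky_k\cos j\theta_k$ for $0\le j<n$. The matrix $(\cos j\theta_k)$ has orthogonal rows of squared length at least $n/2$. In particular $y=(1,\dots,1)$ gives $R_y=1$, so positivity of $\Psi$ gives $\|R_y\|_\infty\le1$ for all $y$.

The map $y\mapsto(r_j)$ has determinant of absolute value at least
$$n^{-n}\,\frac{n!}{n^n}\,(n/2)^{n/2}\ge(e\sqrt{2n})^{-n}.$$
By Blichfeldt's principle, a symmetric convex body in $\mathbb R^n$ of volume $v$ contains at least $2^{-n}v$ integer points. So at least
$$Y=\big(Q/(32e\sqrt{2n})\big)^n$$
choices of $R$ with integer coefficients satisfy $\|R\|_\infty\le Q/32$.

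*Step 3: removing roots of unity.* Fix $q$ and such an $R$. Let $H=\lfloor Q/160\rfloor$. Choose integers $u_0,u_1,u_2\in[-H,H]$ uniformly and independently, and put
$$U=u_0+u_1(z+z^{-1})+u_2(z^2+z^{-2}).$$
Then $\|R+U\|_\infty\le Q/16$.

Let $\zeta$ be a root of unity of order $\ell$. If $\varphi(\ell)\ge6$, then $\zeta+\zeta^{-1}$ has degree at least $3$, so at most one $U$ gives $F_{q,R+U}(\zeta)=0$. Only $O(m^{6/5})$ orders can occur, because $\varphi(\ell)\gg\ell^{5/6}$. For each of the nine orders with $\varphi(\ell)<6$, the probability of vanishing is at most $1/(2H+1)$.

The total probability of a root of unity is thus $O(m^{6/5}Q^{-3}+Q^{-1})$, which is at most $\frac12$ when $C$ is large. Each sum $R+U$ arises from at most $(2H+1)^3$ pairs $(R,U)$. So each $q$ yields at least $Y/2$ Salem numbers, and there are $\gg Q$ values of $q$. ∎

### Conclusion

Landau's inequality $M(f)\le\|f\|_d$ gives $N(d,T)\ge e^{\Lambda(d+1,T^2)}-1$. Together with Proposition 11 for $L=1$ and with (5), this proves (a).

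In the same way, Propositions 11 and 12, the latter with $n=m$, give $\mathrm{Sal}_m(Q)=e^{O(m)}(Q/\sqrt m)^{m+1}$ for $Q\ge C\sqrt m$. Since $k!^2/(2k+1)!\asymp4^{-k}(k+1)^{-1/2}$, we have $\omega_m=e^{O(m)}m^{-(m+1)/2}$. This proves (b).

For (c), suppose $T=o(\sqrt d)$. Proposition 11 and (4) give $\limsup d^{-1}\log N(d,T)\ll L^{-1/2}$ for every fixed $L$, so $\log N(d,T)=o(d)$. The argument for Salem numbers is identical.

Conversely, suppose that $T\ge\varepsilon\sqrt d$, respectively $Q\ge\varepsilon\sqrt m$, along a subsequence. Polynomials with coefficients $\pm1$ give $N(d,T)\ge2^{\min(d+1,\lfloor T^2\rfloor)}$. Proposition 12 with $n=\min(m,\lfloor c^2Q^2/4\rfloor)$ gives $\mathrm{Sal}_m(Q)\ge2^n$ for large $m$. Both bounds are exponential along the subsequence. ∎
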